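\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{lemmaA}{Lemma A}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\Crowd}{\mathcal{C}}

\title{Power-Law Fluctuation Bounds for Activated Random Walk and the Stochastic Sandpile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Start $n$ particles at the origin of $\Z^d$ and let them spread according to activated random walk (internal DLA with a finite sleep rate) or the stochastic sandpile. Levine and Silvestri conjectured, for the first model, that the set $A(n)$ of visited sites is asymptotically a ball, filled at the critical density $\zeta_c$ of the infinite system. We prove this for both models in every dimension, with a power-law error: there is an $\alpha>0$ such that almost surely
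\[ \B_{r-r^{1-\alpha}}\subset A(n)\subset \B_{r+r^{1-\alpha}}\quad\mbox{for all large $n$}, \]
where $r$ is the radius of the ball of volume $n/\zeta_c$. The proof also gives power-law control of the phase transition. The mean number of jumps per site at density $\zeta<\zeta_c$ is bounded by a power of $1/(\zeta_c-\zeta)$, and the stationary density in a box of side $L$ is within a negative power of $L$ of $\zeta_c$.
\end{abstract}

\tableofcontents

\section{Introduction}

Place $n$ particles at the origin of $\Z^d$ and let them move by one of two rules.
\begin{itemize}
\item In {\bf activated random walk} (ARW), each active particle performs simple random walk at rate $1$. When alone at a site it falls asleep at rate $\lambda\in(0,\infty)$, and it wakes when another particle arrives. All particles start active.
\item In the {\bf stochastic sandpile}, a site holding at least two particles topples, sending two of them to independently chosen uniform neighbors. This is the abelian version of Manna's model \cite{Manna}.
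\end{itemize}
Eventually all motion stops. Write $\xi_n\in\{0,1\}^{\Z^d}$ for the final configuration and $A(n)$ for the set of sites visited along the way.

At $\lambda=\infty$, ARW is internal diffusion limited aggregation (IDLA), whose shape is well understood. Lawler, Bramson and Griffeath \cite{LBG} proved convergence to a ball, and Lawler \cite{Lawler} gave a power-law bound on the error. Jerison, Levine and Sheffield \cite{JLS12,JLS13} and Asselah and Gaudilli\`ere \cite{AG} brought the error down to logarithmic size. The method of \cite{JLS12} is to sum a discrete harmonic function over the particles. The sum is a martingale, and it detects a bump in the boundary because the interior of the cluster is full and contributes a known amount.

For the two models above the martingales survive, but the interior has holes, and no conservation law fixes their density. The theory of self-organized criticality \cite{BTW,DMVZ} predicts that the system selects the critical density of a phase transition, defined as follows. Start with independent Poisson($\zeta$) numbers of particles at the sites of $\Lambda_L=[-L,L]^d\cap\Z^d$, and discard particles that leave $\Lambda_L$. Under the usual coupling (Section~\ref{sec:stacks}) the number of jumps out of the origin increases with $L$ to a limit $u_\infty$. Set
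\[ \zeta_c=\sup\{\zeta\ge0 \mid \PP_\zeta(u_\infty<\infty)=1\}. \]
This is the threshold for fixation of the infinite system \cite{RS,RSZ}, and $0<\zeta_c<1$ for both models in all dimensions; see \cite{RS,SiT,StT,AFG,CFT} and the references there.

Levine and Silvestri \cite[Conjectures 1, 2 and 12]{LS24} conjectured that the ARW aggregate is asymptotically a Euclidean ball of uniform density $\zeta_c$. Progress has been concentrated in dimension one. After bounds in \cite{LS21}, Hoffman, Johnson and Junge \cite{HJJ} proved that the aggregate on $\Z$ has density $\zeta_c$, as does the stationary state on a long interval. Forien \cite{Forien} gave another proof of the latter statement, and Johnson, Junge and Meisel \cite{JJM} extended it to subintervals of logarithmic length. Beck-Tiefenbach, Kaiser and \"Uberbacher \cite{BKU} found the shape on $\Z$ for a different random toppling rule, which leaves at most one hole.

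Our main result proves the conjectured shape in every dimension, with an error smaller than the radius by a power. Let $\B_r=\{x\in\Z^d \mid |x|<r\}$, and let $\omega_d$ be the volume of the unit ball in $\R^d$. A \emph{box} is a product of integer intervals. Each of the following theorems holds for both models, for all $d\geq1$ and all $\lambda$.

\begin{theorem}\label{thm:ball}
There is an $\alpha>0$, depending only on $d$ and $\lambda$, such that the following holds for all large $n$. Define $r$ by $n=\zeta_c\omega_dr^d$. With probability at least $1-e^{-r^\alpha}$,
\[ \B_{r-r^{1-\alpha}}\subset A(n)\subset\B_{r+r^{1-\alpha}}, \]
and every box $\Lambda$ satisfies
\[ \Big|\sum_{x\in\Lambda}\xi_n(x)-\zeta_c\,\#(\Lambda\cap\B_r)\Big|\le r^{d-\alpha}. \]
\end{theorem}

By Borel--Cantelli, these estimates almost surely hold for all large $n$.

To obtain a power in Theorem~\ref{thm:ball}, one has to show that a box of side $\epsilon^{-C}$ is already large enough to distinguish the densities $\zeta_c-\epsilon$ and $\zeta_c+\epsilon$. In the language of critical phenomena, the correlation length exponent must be shown to be finite. The next two theorems express this directly. The first concerns the approach to $\zeta_c$ from below.

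\begin{theorem}\label{thm:subcritical}
There are $C,\alpha>0$, depending only on $d$, such that for every $\zeta<\zeta_c$,
\[ \PP_\zeta(u_\infty>h)\le e^{-h^\alpha}\qquad\mbox{for all }h\ge C(\zeta_c-\zeta)^{-C}. \]
In particular, after increasing $C$, we have $\EE_\zeta u_\infty\le C(\zeta_c-\zeta)^{-C}$.
\end{theorem}

The second concerns the \emph{driven-dissipative chain} on $\Lambda_L$. One step of this chain adds an active particle at a uniform site and runs the dynamics to completion, discarding particles that leave $\Lambda_L$.

\begin{theorem}\label{thm:box}
There is an $\alpha>0$, depending only on $d$, such that the following holds for all large $L$. If $\xi$ is a stationary configuration of the driven-dissipative chain on $\Lambda_L$, then with probability at least $1-e^{-L^\alpha}$, every box $\Lambda\subset\Lambda_L$ satisfies
\[ \Big|\sum_{x\in\Lambda}\xi(x)-\zeta_c\,\#\Lambda\Big|\le L^{d-\alpha}. \]
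\end{theorem}

Convergence of the stationary density to $\zeta_c$ is known as the density conjecture \cite{DMVZ,HJJ}. The point of Theorem~\ref{thm:box} is the rate. We are not aware of earlier power-law bounds of the kind in these three theorems, even for $d=1$. Our exponents are small, and we do not determine the true order of the fluctuations; see Section~\ref{sec:conclusion}.

\section{Power-law bounds}\label{sec:main}

We work with the odometer, which counts the jumps out of each site. It is the least function satisfying a system of random local inequalities, so it can be pictured as a surface that rises until it gets stuck. Its Laplacian records the final density. Sections~\ref{sec:stacks}--\ref{sec:nets} collect the tools we need; three of their proofs are deferred to the appendix.

Section~\ref{sec:threshold} introduces a finite-size substitute $z(s)$ for the critical density. At density $z(s)$, boxes much larger than $s$ stop the surface quickly. At density $z(s)+t$, a box of size $\ell\le s$ has at least a fixed chance of letting the surface rise by order $t\ell^2$. That chance does not depend on $t$, and the power law comes from keeping every later constant independent of $t$ as well.

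The main task is to show that the final density in a cube of side $s$ cannot be much above $z(s)$. There are too many places where the surface could stop for a direct union bound. We therefore look at \emph{crowded} cubes, in which the excess density grows at most very slowly on passing to subcubes. In such a cube the density is nearly constant. The surface is then determined up to a harmonic function, and harmonic functions have very little entropy. This makes a crowded cube unlikely (Section~\ref{sec:unlikely}). Since its excess is spread evenly, a crowded cube also contains two disjoint smaller ones (Section~\ref{sec:two}). The excess can never pass $1$, so an excess of $L^{-\alpha}$ at the top forces a tree of crowded cubes whose number of leaves is a power of $L$. Sections~\ref{sec:rate} and~\ref{sec:point} deduce the theorems.

Several ingredients come from earlier work. The surface picture is standard in physics \cite{LW}. The use of least action as a comparison principle follows Pegden and Smart \cite{PS}, and patching local barriers by taking their minimum appears in the work of Dirr, Dondl and Scheutzow on pinning \cite{DDS}. Sidoravicius and Teixeira \cite{SiT} used renormalization and soft local times for these models at low density. The search for scales at which a monotone quantity barely changes is in the spirit of quantitative homogenization \cite{CS,AS}.

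The letters $C$ and $c$ denote positive constants that may change from line to line. They depend only on $d$ unless we say otherwise. A quantity is {\bf negligible} if it is at most $e^{-L^c}$ for all $L\ge C$. An event holds with {\bf overwhelming probability} if its complement has negligible probability.

\subsection{Stacks and least action}\label{sec:stacks}

Write $\Lambda(y,\ell)=y+\Lambda_\ell$. For $D\subset\Z^d$, let $\partial D$ be the outer vertex boundary and $\bar D=D\cup\partial D$. Let
\[ \Delta f(x)=\frac1{2d}\sum_{y\sim x}(f(y)-f(x)), \]
so that $\Delta|x|^2=1$. For finite $V$, the function $G_V\sigma=\sum_{y\in V}G_V(\cdot,y)\sigma(y)$ vanishes off $V$ and satisfies $\Delta G_V\sigma=-\sigma$ on $V$. We use standard random walk estimates from \cite[Chapters 4 and 6]{LL}. If $V$ lies in a cube of side $10L$, then $G_V(x,y)\le CL(1+|x-y|)^{1-d}$. Hence, for $m\geq1$,
\begin{equation}\label{eq:smallset}
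|G_V\sigma|\le CLm^{1/d}\qquad\mbox{if $|\sigma|\le1$ and }\textstyle\sum|\sigma|\le m.
\end{equation}
If the $\eta(y)$ are independent Poisson variables with bounded means, then $G_V\eta(x)$ has variance at most $CL^3$ and coefficients at most $CL$. By Bernstein's inequality, with overwhelming probability
\begin{equation}\label{eq:poisson}
\max|G_V(\eta-\EE\eta)|\le L^{1.6}.
\end{equation}

We describe both models by stacks of instructions, following \cite{DF,RS}. Each site $x$ has independent uniform neighbors $I_x(1),I_x(2),\ldots$, and the $k$th particle to leave $x$ goes to $I_x(k)$. Each site also has \emph{capacities} $\chi_x(0),\chi_x(1),\ldots\in\{0,1\}$. After $k$ jumps out of $x$, a further jump is \emph{legal} if $x$ holds more than $\chi_x(k)$ particles.
\begin{itemize}
\item For ARW, the $\chi_x(k)$ with $k\ge1$ are independent Bernoulli variables of mean $q=\lambda/(1+\lambda)$, independent of the jumps. The variable $\chi_x(k)$ records whether a sleep instruction follows the $k$th jump instruction. This encodes the usual rule, because the number of particles at $x$ cannot decrease between jumps out of $x$.
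\item For the sandpile, $\chi_x(k+1)=1-\chi_x(k)$. Two consecutive jumps make up a toppling.
\end{itemize}
The models in the introduction have the \emph{standard} initial capacities $\chi_x(0)$: independent Bernoulli($q$) for ARW, and all equal to $1$ for the sandpile. We call the stacks \emph{balanced} if the $\chi_x(0)$ are independent Bernoulli($q$) for ARW, or independent Bernoulli($1/2$) for the sandpile. Unless one of these choices is specified, the initial capacities are arbitrary and deterministic, and our estimates are uniform in them.

An \emph{odometer} is a function with values in $\{0,1,2,\ldots\}$. Applying an odometer $f$ to a configuration $\eta$ gives
\[ \eta^f(x)=\eta(x)-f(x)+\sum_{y\sim x}\#\{1\le k\le f(y)\mid I_y(k)=x\}, \]
which may be negative. We say that $f$ \emph{stabilizes} $\eta$ on $D$ if $\eta^f(x)\le\chi_x(f(x))$ for all $x\in D$. This involves only the values of $f$ and the stacks on $\bar D$. The basic monotonicity is:
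\begin{equation}\label{eq:monotone}
\mbox{if $g(x)=f(x)$ and $g\le f$ at the neighbors of $x$, then $\eta^g(x)\le\eta^f(x)$.}
\end{equation}

\begin{definition}
An odometer $f$ is {\bf minimal} on $Q$ if it stabilizes $\eta$ on $Q$ and has the following property. Whenever $D\subset Q$ and $g$ stabilizes $\eta$ on $D$ with $g\ge f$ on $\partial D$, we have $g\ge f$ on $D$.
\end{definition}

\begin{lemma}[Least action]\label{lem:least}
Let $V$ be finite. All maximal sequences of legal jumps from sites of $V$ have the same odometer $u_V$. If $f$ stabilizes $\eta$ on $V$, then $u_V\le f$ on $V$. Moreover, $u_V$ is nondecreasing in $\eta$ and in $V$, and is minimal on $V$.
\end{lemma}

\begin{proof}
By \eqref{eq:monotone}, the first jump that takes a legal sequence above $f$ cannot be legal. Walking each particle out of $V$ shows that some stabilizing $f$ exists almost surely. Uniqueness and monotonicity follow. Given $D$ and $g$ as in the definition, replace $u_V$ by $\min(u_V,g)$ on $D$. By \eqref{eq:monotone} the result stabilizes $\eta$ on $V$, so it is at least $u_V$.
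\end{proof}

The next lemma plays the part of the harmonic martingales of \cite{JLS12}. It is proved in Appendix~\ref{app:walks}.

\begin{lemma}\label{lem:potential}
Fix $V\subset\Lambda_{2L}$ and $\eta$. Perform legal jumps in $V$ until a stopping time, obtaining an odometer $f$ and a configuration $\xi=\eta^f$. With overwhelming probability,
\[ |f-G_V(\eta-\xi)|\le L^{0.56}\sqrt{G_V\eta+L^2}\quad\mbox{on }V. \]
In particular the left side is at most $L^{1.6}$ wherever $G_V\eta\le L^{2.05}$.
\end{lemma}

\subsection{Comparison with a Poisson start}\label{sec:poisson}

For a Poisson($\zeta$) configuration and independent balanced stacks, let
\[ p(\zeta,\ell,h)=\PP(\max u_{\Lambda_\ell}>h). \]
This is nondecreasing in $\zeta$ and $\ell$, nonincreasing in $h$, and continuous in $\zeta$.

\begin{definition}
Given a configuration $\eta$ and a real function $W$, let $\Pin(D,W,h)$ be the event that some odometer $f$ stabilizes $\eta$ on $D$ and satisfies $|f-W|\le h$ on $\bar D$.
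\end{definition}

This event depends only on the stacks in $\bar D$. According to the following lemma, its probability is governed by the density $\eta+\Delta W$, whatever $\eta$ and the initial capacities may be.

\begin{lemma}\label{lem:compare}
Let $D=\Lambda(y,\ell)$ and $D'=\Lambda(y,\ell+2)$, where $\ell\le2L$. Let $\eta$ and $W$ be deterministic, with $L^{1.5}\le W\le2L^{2.05}$ on $\overline{D'}$ and $\rho:=\eta+\Delta W\le3$ on $D'$. Let $\zeta\ge L^{-1/5}$ and $h\ge L^{1.6}$. The following hold up to negligible additive errors.
\begin{itemize}
\item[\em (a)] If $\rho\le\zeta-L^{-1/5}$ on $D$, then $\PP(\Pin(D,W,2h))\ge1-p(\zeta,\ell,h)$.
\item[\em (b)] If $\rho\ge\zeta+L^{-1/5}$ on $D$, then $\PP(\Pin(D,W+2h,h))\le1-p(\zeta,\ell,4h)$.
\end{itemize}
Part {\em (a)} remains true without the upper bound on $W$, if $|f-W|\le2h$ is required only at sites where $W\le2L^{2.05}$.
\end{lemma}

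The proof, in Appendix~\ref{app:compare}, moves the particles as independent random walks with mean odometer $W$, and shows that what remains is close to a Poisson configuration with balanced stacks.

\subsection{Dyadic averages and harmonic nets}\label{sec:nets}

A \emph{dyadic cube} of side $s=2^k$ is a set $Q=sy+\{0,\ldots,s-1\}^d$ with $y\in\Z^d$. Let $Q^\circ$ be the concentric cube of side $s/2$. Write $\xi_Q$ for the average of $\xi$ over $Q$, and $\xi^{(s)}$ for the function equal to $\xi_Q$ on each dyadic cube $Q$ of side $s$. Let $\|\xi\|_{1,Q}$ and $\|\xi\|_{\infty,Q}$ be the average and the maximum of $|\xi|$ on $Q$.

\begin{lemma}\label{lem:dyadic}~
\begin{itemize}
\item[\em (a)] Let $\xi$ be a function on a dyadic cube $Q$ of side $s$. There is a function $\phi_Q$ with $\Delta\phi_Q=\xi-\xi_Q$ on $Q$ such that, for $p=1$ and $p=\infty$,
\[ \|\phi_Q\|_{p,Q}\le Cs^2\sum_{j=1}^{\log_2s}2^{-j}\,\|\xi^{(2^{-j}s)}-\xi_Q\|_{p,Q}. \]
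\item[\em (b)] If $0\le\xi\le1$ is supported in $V\subset\Lambda_L$ and $s\le L$, then $|G_V(\xi-\xi^{(s)})|\le CsL$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the fundamental solution of $\Delta$ on $\Z^d$, so that $|\nabla\Gamma(x)|\le C(1+|x|)^{1-d}$. Suppose $\sigma$ has mean zero on each dyadic cube of side $m$, and let $\hat\sigma$ equal $\max|\sigma|$ on each such cube. The $L^1$ Poincar\'e inequality, applied to $\Gamma(x-\cdot)$ in each cube, gives
\begin{equation}\label{eq:dipole}
|\Gamma*\sigma(x)|\le Cm\sum_y(1+|x-y|)^{1-d}\hat\sigma(y).
\end{equation}
The kernel on the right sums to at most $Cs$ over any cube of side $s$.

For (a), take $\phi_Q=\Gamma*((\xi-\xi_Q)\one_Q)$ and apply \eqref{eq:dipole} to each difference $\sigma=(\xi^{(m/2)}-\xi^{(m)})\one_Q$, noting that $\|\hat\sigma\|_{p,Q}\le2^d\|\sigma\|_{p,Q}$. For (b), take $\sigma=\xi-\xi^{(s)}$. Then $|\Gamma*\sigma|\le CsL$ everywhere. Since $G_V\sigma+\Gamma*\sigma$ is harmonic in $V$, the maximum principle finishes the proof.
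\end{proof}

We also need a standard entropy estimate, proved in Appendix~\ref{app:net}.

\begin{lemma}\label{lem:net}
For each $\epsilon>0$ there is a $C_\epsilon$ with the following property. Let $Q$ be a dyadic cube of side at least $C_\epsilon$, and let $h>0$ and $R\ge2$. Let $\mathcal W$ be a family of functions on $\bar Q$ such that for all $W,W'\in\mathcal W$,
\[ \Delta(W-W')\mbox{ is constant on }Q,\qquad\|W-W'\|_{1,Q}\le Rh. \]
Then $\mathcal W$ has a subfamily of size at most $\exp(C_\epsilon R^\epsilon)$ such that every member of $\mathcal W$ is within $h$ of a member of the subfamily, uniformly on $Q^\circ$.
\end{lemma}

We call such a subfamily a \emph{net of precision $h$}.

\subsection{The finite-size threshold $z(s)$}\label{sec:threshold}

Let $K=2^{20}$. We first show that a small odometer at one scale forces a relatively smaller one at the next, at a slightly lower density.

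\begin{lemma}\label{lem:step}
There are constants $C_0\ge1$ and $c_0>0$ such that for all large $\ell$, if $\delta\ge\ell^{-1/20}$ and $100\delta\le\zeta\le2$, then
\[ p(\zeta-20\delta,K\ell,31\delta\ell^2)\le C_0\,p(\zeta,\ell,\delta\ell^2)^2+e^{-\ell^{c_0}}. \]
\end{lemma}

\begin{proof}
Put $L=K\ell$, $h=\delta\ell^2$, $\zeta'=\zeta-20\delta$ and $G=G_{\Lambda_{2L}}$. Note that $h\ge L^{1.6}$. Call $\eta$ \emph{$k$-level} if there is a function $\psi$ with $0\le\psi\le kh$ and $\eta+\Delta\psi\le\zeta'$ on $\Lambda_{2L}$. We claim that for $k\le14$, every $k$-level $\eta$, and all initial capacities,
\begin{equation}\label{eq:onetry}
\PP(\max u_{\Lambda_L}>(k+7)h)\le p':=Cp(\zeta,\ell,h)+e^{-L^c}.
\end{equation}

Choose at most $C$ points $y\in\Lambda_L$ so that every site of $\Lambda_L$ is within distance $\ell/2$ of one of them. For each $y$, apply Lemma~\ref{lem:compare}(a) on $D_y=\Lambda(y,\ell)$ to
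\[ W_y(x)=\psi(x)+h+16\delta|x-y|^2, \]
for which $\eta+\Delta W_y\le\zeta-4\delta$. With probability at least $1-p'$ we obtain, for every $y$, an odometer $f_y$ that stabilizes $\eta$ on $D_y$ and has $|f_y-W_y|\le2h$ on $\bar D_y$. Define
\[ f(x)=\min\{f_y(x)\mid x\in\bar D_y\}\quad\mbox{for }x\in\Lambda_L, \]
and $f=0$ elsewhere. Using the nearest $y$ gives $f\le\psi+7h$ on $\Lambda_L$, while $f_y\ge\psi+15h$ on $\partial D_y$. So the minimum at $x$ is attained by a $y$ with $x\in D_y$, and then $f\le f_y$ at all neighbors of $x$. By \eqref{eq:monotone}, $f$ stabilizes $\eta$ on $\Lambda_L$. Lemma~\ref{lem:least} gives \eqref{eq:onetry}.

Now let $\eta$ be Poisson($\zeta'$) on $\Lambda_{2L}$. By \eqref{eq:poisson} it is $2$-level with overwhelming probability, with $\psi=G(\eta-\zeta')+h$. Perform legal jumps in $\Lambda_L$ until none is left or the odometer $f$ first exceeds $9h$ somewhere. By \eqref{eq:onetry}, the second outcome has probability at most $p'$ when $\eta$ is $2$-level. Let $\xi$ be the configuration at this time, and put
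\[ \psi'=\psi-G(\eta-\xi)+11h. \]
Then $\xi+\Delta\psi'=\zeta'$ on $\Lambda_{2L}$. Since $0\le f\le10h$, Lemma~\ref{lem:potential} gives $0\le\psi'\le14h$ with overwhelming probability, so $\xi$ is $14$-level. Given the past and the current capacities, the unused stacks have their original law, with those capacities as initial ones. We may therefore apply \eqref{eq:onetry} a second time. The total odometer exceeds $10h+21h$ with probability at most $p'^2$ plus a negligible error.
\end{proof}

Let $p_0=1/(2eC_0)$ and let $\ell_0$ be a large constant. Call a triple $(\zeta,\ell,\delta)$, with $\ell$ an integer, \emph{admissible} if
\[ \ell\ge\ell_0,\qquad\delta\ge\ell^{-1/20},\qquad100\delta\le\zeta\le2,\qquad p(\zeta,\ell,\delta\ell^2)\le p_0. \]

\begin{definition}
For $s\ge1$, let $z(s)$ be the largest value of $\zeta-100\delta$ over admissible triples with $\ell\le s$. If there are none, let $z(s)=0$.
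\end{definition}

The admissible triples with a given $\ell$ form a compact set, so the maximum exists. The function $z$ is nondecreasing and at most $2$. Let
\[ \zeta_*=\lim_{s\to\infty}z(s). \]

\begin{lemma}\label{lem:z}
There is a constant $a>0$ for which the following hold.
\begin{itemize}
\item[\em (a)] If $\ell_0\le\ell\le s$ and $200\ell^{-1/20}\le t\le2-z(s)$, then
\[ p(z(s)+t,\ell,t\ell^2/200)>p_0. \]
\item[\em (b)] If $\ell\ge Ks$ and $h\ge K^2(z(\ell)-z(s))(s/\ell)^{1/20}\ell^2$, then
\[ p(z(s),\ell,h)\le\exp(-(\ell/s)^a). \]
\end{itemize}
\end{lemma}

\begin{proof}
If (a) failed, then $(z(s)+t,\ell,t/200)$ would be admissible, giving $z(s)\ge z(s)+t/2$.

Part (b) is trivial if $z(s)=0$. Otherwise let $(\zeta,m,\delta)$ attain $z(s)$, and put
\[ \delta_k=2^{-k}\delta,\qquad m_k=K^km,\qquad\zeta_0=\zeta,\qquad\zeta_{k+1}=\zeta_k-20\delta_k. \]
These triples satisfy the hypotheses of Lemma~\ref{lem:step}, and $\zeta_k\ge\zeta-40\delta\ge z(s)$. The numbers $x_k=2C_0\,p(\zeta_k,m_k,\delta_km_k^2)$ thus obey
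\[ x_0\le e^{-1},\qquad x_{k+1}\le x_k^2/2+2C_0\exp(-m_k^{c_0}). \]
Let $a=\min(1/20,c_0)$. If $\ell_0$ is large, induction gives $x_k\le\exp(-K^{ak})$. In particular $(\zeta_1,m_1,\delta_1)$ is admissible, so $z(\ell)\ge\zeta-70\delta$, and hence $\delta\le z(\ell)-z(s)$. Now choose $k$ with $m_{k-1}<\ell\le m_k$. Then $K^k\ge\ell/s$ and $\delta_km_k^2\le K^2\delta(s/\ell)^{1/20}\ell^2\le h$. The claim follows from the monotonicity of $p$.
\end{proof}

\subsection{Crowded cubes are unlikely}\label{sec:unlikely}

In this section and the next we fix $L$, a configuration $\eta$, and the initial capacities. All dyadic cubes lie in $\Lambda_L$.

\begin{definition}
Let $Q$ be a dyadic cube of side $s$. A {\bf profile} on $Q$ is a function $F$ on $\bar Q$ such that
\[ s^2\le F\le L^{2.05}\quad\mbox{and}\quad\xi:=\eta+\Delta F\in[0,1]\qquad\mbox{on }Q. \]
It is {\bf realized} if some odometer $f$ that is minimal on $Q$ satisfies $|f-F|\le L^{1.6}$ on $Q$. The {\bf excess} of $Q$ for this profile is $t(Q)=\xi_Q-z(s)$.
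\end{definition}

Being a profile is a deterministic condition, and being realized depends only on the stacks in $\bar Q$. Both properties pass to subcubes. Our goal is the following.

\begin{proposition}\label{prop:noexcess}
With overwhelming probability, every realized profile on every dyadic cube $Q$ of side at least $L^{0.99}$ has $t(Q)\le L^{-c}$.
\end{proposition}

Let $\gamma\in(0,1/8]$ be a small constant, to be chosen later.

\begin{definition}
A dyadic cube $Q$ of side $s$ is {\bf crowded} for a given profile if $t(Q)>0$ and
\[ t(Q')\le2^{\gamma j}t(Q)\quad\mbox{for every dyadic $Q'\subset Q$ of side $2^{-j}s$}. \]
Its {\bf rank} is $N=\lfloor\log_2(s\,t(Q)^{2/\gamma}L^{-0.98})\rfloor$.
\end{definition}

Every cube with positive excess contains a crowded one: take a subcube that maximizes $(\mbox{excess})\cdot(\mbox{side})^\gamma$. Define $\tau=\tau(s,N)$ by $s\tau^{2/\gamma}=2^NL^{0.98}$, so that $\tau\le t(Q)\le2\tau$. Since $t(Q)\le1$ and $s\le3L$, a crowded cube of rank $N\ge0$ has
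\begin{equation}\label{eq:range}
s\ge L^{0.98},\qquad\tau^{2/\gamma}\ge L^{-0.03},\qquad\tau\ge L^{-0.01}.
\end{equation}

Let $Q$ be crowded, and abbreviate $t=t(Q)$ and $\xi_j=\xi^{(2^{-j}s)}$. The definition says that on $Q$,
\[ (\xi_j-\xi_Q)+\big(z(s)-z(2^{-j}s)\big)\le(2^{\gamma j}-1)t. \]
The first term has mean zero and the second is nonnegative. Therefore
\begin{gather}
-2^{dj}(2^{\gamma j}-1)t\le\xi_j-\xi_Q\le(2^{\gamma j}-1)t,\label{eq:even}\\
z(s)-z(2^{-j}s)\le(2^{\gamma j}-1)t,\label{eq:drift}
\end{gather}
and $\|\xi_j-\xi_Q\|_{1,Q}\le2(2^{\gamma j}-1)t$. By Lemma~\ref{lem:dyadic}(a),
\begin{equation}\label{eq:L1}
\|\phi_Q\|_{1,Q}\le C\gamma\tau s^2.
\end{equation}
The function $W=F-\phi_Q$ satisfies $\eta+\Delta W=\xi_Q$ on $Q$. So the difference of two functions of this form has constant Laplacian, as Lemma~\ref{lem:net} requires.

For an integer $N\ge0$ and a deterministic function $P$, let $\Crowd(Q,N,P)$ be the event that there is a realized profile $F$ on $Q$ for which $Q$ is crowded of rank $N$ and
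\begin{equation}\label{eq:located}
\|F-P\|_{1,Q^\circ}\le\tau s^2.
\end{equation}

\begin{lemma}[Crowded cubes are unlikely]\label{lem:unlikely}
Let $\epsilon_0>0$. If $\gamma$ is small enough, then for all large $L$ and all $Q$, $N\ge0$ and $P$,
\[ \PP(\Crowd(Q,N,P))\le\epsilon_0. \]
\end{lemma}

\begin{proof}
We choose first a large integer $J$, then $\gamma$ small, then $L$ large. Fix a dyadic cube $T\subset Q^\circ$ of side $s/4$. Consider all profiles for which $Q$ is crowded of rank $N$ and \eqref{eq:located} holds. Call such a profile \emph{even} if
\[ \xi_j\ge\xi_Q-2^{j/2}t\quad\mbox{on $T$, for all }j\ge J, \]
and \emph{uneven} otherwise. To realize an even profile, the surface must stop in many boxes where it could have risen. To realize an uneven one, it must rise through a box where it should have stopped.

\medskip\noindent\emph{Even profiles.} Apply Lemma~\ref{lem:dyadic}(a) on $T$ with $p=\infty$. For $j\ge J$ we have $|\xi_j-\xi_Q|\le2^{j/2}t$ on $T$. For $j<J$, the bounds \eqref{eq:even} make $|\xi_j-\xi_Q|/t$ as small as we like once $\gamma$ is small. Thus
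\[ \|\phi_T\|_{\infty,T}\le\theta\tau s^2,\quad\mbox{where }\theta=C2^{-J/2}, \]
and $z(s)+\tau/2\le\xi_T\le1$.

By \eqref{eq:located} and Lemma~\ref{lem:net}, the functions $F-\phi_T$ have a net of precision $\theta\tau s^2$ and size at most $\exp(C\theta^{-1/4})$. If an even profile is realized by $f$, then some $W$ in the net satisfies
\[ |f-W|\le h:=3\theta\tau s^2\quad\mbox{on }T^\circ. \]
Here \eqref{eq:range} lets us absorb the error $L^{1.6}$.

Let $\ell=\lceil100\sqrt\theta\,s\rceil$, so that $4h\le(\tau/4)\ell^2/200$. Place $c\theta^{-d/2}$ disjoint cubes $\Lambda(y,\ell+3)$ in $T^\circ$. All the events $\Pin(\Lambda(y,\ell),W,h)$ must occur, and for fixed $W$ they are independent. Apply Lemma~\ref{lem:compare}(b) to $W-2h$, which is at least $s^2/2$, with $\zeta=z(s)+\tau/4$. By Lemma~\ref{lem:z}(a), each event has probability at most $1-p_0/2$. Hence the probability that some even profile is realized is at most
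\[ \exp(C\theta^{-1/4}-c\theta^{-d/2}), \]
which is less than $\epsilon_0/2$ for large $J$.

\medskip\noindent\emph{Uneven profiles.} There are an index $i\ge J$ and a dyadic cube $T'\subset T$ of side $2^{-i}s$ with $\xi_Q-\xi_{T'}>2^{i/2}t$. Among the dyadic subcubes of $T'$, choose $H$ to maximize $|\xi_H-\xi_Q|\cdot(\mbox{side})^{2\gamma}$. Let $m=2^{-j}s$ be its side and $v=|\xi_H-\xi_Q|$. Then $j\ge J$ and
\begin{equation}\label{eq:deep}
v\ge2^{i/2}\,2^{2\gamma(j-i)}t\ge2^{J/4}\,2^{2\gamma j}t.
\end{equation}
Comparing with \eqref{eq:even}, we see that $\xi_H=\xi_Q-v$ and $v\le2^{(d+1)j}t$. Since $v\le1$, \eqref{eq:range} and \eqref{eq:deep} give $2^j\le L^{0.01}$. Put $m_0=2^{-2j}s$. By \eqref{eq:drift} and \eqref{eq:deep},
\begin{equation}\label{eq:below}
z(s)-z(m_0)\le2^{-J/4}v,\qquad\xi_H=z(s)+t-v\le z(m_0)-v/2.
\end{equation}

By the choice of $H$, we have $|\xi_{j+k}-\xi_Q|\le2^{2\gamma k}v$ on $H$. In particular $\xi_{j+k}-\xi_H\ge-(2^{2\gamma k}-1)v$ there. As this difference has mean zero on $H$,
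\[ \|\xi_{j+k}-\xi_H\|_{\infty,H}\le v\min\{2^{dk}(2^{2\gamma k}-1),\,2^{1+2\gamma k}\}. \]
By Lemma~\ref{lem:dyadic}(a) and dominated convergence, $\|\phi_H\|_{\infty,H}/(vm^2)$ is bounded by a function of $\gamma$ that tends to $0$ with $\gamma$.

Let $v_0$ be the power of $2$ with $v/2<v_0\le v$, and sort the uneven profiles by $(j,H,v_0)$. For each $j$ there are at most $Cj2^{dj}$ classes. Fix a class and let $\ell=m/8$. By \eqref{eq:located}, $\|F-P\|_{1,H}\le2^{(d+2)j}v_0m^2$. So for any $\epsilon>0$, the functions $F-\phi_H$ from this class have a net of precision $v_0\ell^2/100$ and size at most $\exp(C_\epsilon2^{\epsilon j})$. If a profile in the class is realized by $f$, then some $W$ in the net satisfies
\begin{equation}\label{eq:close}
|f-W|\le v_0\ell^2/32\quad\mbox{on }H^\circ.
\end{equation}

Fix such a $W$. Let $y$ be a central site of $H$, let $D=\Lambda(y,\ell)$, and set
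\[ W^*(x)=W(x)+\frac{v_0}4\Big(|x-y|^2-\frac{\ell^2}2\Big). \]
Then $W^*\ge W+v_0\ell^2/8$ on $\partial D$, and $W^*(y)=W(y)-v_0\ell^2/8$. Suppose $\Pin(D,W^*,v_0\ell^2/32)$ occurs, with odometer $g$. By \eqref{eq:close}, $g>f$ on $\partial D$ and $g(y)<f(y)$, contradicting the minimality of $f$. So this event must fail.

On the other hand, $W^*\ge s^2/2$ on $H^\circ$, and \eqref{eq:below} gives $0\le\eta+\Delta W^*\le z(m_0)-v_0/4$. For large $J$ we also have $\ell\ge Km_0$ and $K^2(z(\ell)-z(m_0))\le v_0/64$. By Lemma~\ref{lem:compare}(a) with $\zeta=z(m_0)$ and Lemma~\ref{lem:z}(b), the event fails with probability at most $\exp(-(2^j/8)^a)+e^{-L^c}$. Since $2^j\le L$, this is at most $C\exp(-c2^{cj})$.

Taking $\epsilon$ smaller than the last exponent $c$, we find that some uneven profile is realized with probability at most
\[ \sum_{j\ge J}Cj2^{dj}\exp(C_\epsilon2^{\epsilon j}-c2^{cj}). \]
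The constants do not depend on $J$ or $\gamma$, so the sum is less than $\epsilon_0/2$ for large $J$.
\end{proof}

\subsection{One crowded cube implies two}\label{sec:two}

We now improve the constant bound of Lemma~\ref{lem:unlikely} to one that is doubly exponential in the rank.

\begin{lemma}[One crowded cube implies two]\label{lem:two}
There are constants $\gamma,b>0$ and $M\ge1$ such that for all large $L$ and all $Q$, $N\ge0$ and $P$,
\[ \PP(\Crowd(Q,N,P))\le\exp(-M2^{bN}). \]
\end{lemma}

\begin{proof}
Let $\kappa=4\cdot8^d$ and $N_1=2\kappa+6$, and define $b$ by $2^{bN_1}=3/2$. The constant $M$ will be fixed below, independently of $\gamma$. We then take $\gamma$ small enough that Lemma~\ref{lem:unlikely} holds with $\epsilon_0=\exp(-M2^{bN_1})$. This settles the case $N\le N_1$.

For $N>N_1$ we use induction on the side $s$ of $Q$; by \eqref{eq:range} the event is empty for small $s$. Fix dyadic cubes $T_1,T_2\subset Q^\circ$ of side $s/8$ such that $\bar T_1$ and $\bar T_2$ are disjoint. Let $F$ be a profile for which $Q$ is crowded of rank $N$ and \eqref{eq:located} holds. By \eqref{eq:even} and the monotonicity of $z$, for small $\gamma$,
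\[ t(T_i)\ge\big(1-8^d(2^{3\gamma}-1)\big)t\ge2^{-\kappa\gamma}t\ge t/2. \]
Let $Q_i\subset T_i$ maximize $(\mbox{excess})\cdot(\mbox{side})^\gamma$. It is crowded. Denote its side by $s_i=2^{-j_i}s$, its excess by $t_i$ and its rank by $N_i'$. Then $t_i\ge t/2$ and $s_it_i^{1/\gamma}\ge2^{-\kappa-3}st^{1/\gamma}$. Squaring the last inequality and dividing by $s_i$ gives
\begin{equation}\label{eq:rank}
N_i'\ge N-N_1+j_i.
\end{equation}
Thus the rank drops by less than $N_1$, and $j_i\le N_i'$. A much smaller cube $Q_i$ is costly to specify, but it has a correspondingly large rank.

Fix the values of $Q_i$ and $N_i'$, and put $\tau_i=\tau(s_i,N_i')\ge\tau/4$. By \eqref{eq:located}, every profile that leads to these values has
\[ \|F-P\|_{1,Q_i}\le4\cdot2^{(d+2)j_i}\tau_is_i^2. \]
By \eqref{eq:L1} and Lemma~\ref{lem:net}, the corresponding functions $F-\phi_{Q_i}$ have a deterministic net of precision $\tau_is_i^2/2$ and size at most $\exp(C2^{bj_i})$. Using \eqref{eq:L1} again, for small $\gamma$ some member $P_i$ of this net has $\|F-P_i\|_{1,Q_i^\circ}\le\tau_is_i^2$.

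So if $F$ is realized, both $\Crowd(Q_1,N_1',P_1)$ and $\Crowd(Q_2,N_2',P_2)$ occur. These events depend on disjoint sets of stacks and are independent. There are at most $2^{dj}$ choices of $Q_i$ with $j_i=j$. By \eqref{eq:rank} and the inductive hypothesis,
\[ \PP(\Crowd(Q,N,P))\le\Big(\sum_{N'\ge N-N_1}\ \sum_{0\le j\le N'}2^{dj}\exp\big(C2^{bj}-M2^{bN'}\big)\Big)^2. \]
The constants $C$ and $b$ depend only on $d$. If $M$ is large, the double sum is at most
\[ \exp\big(-\tfrac34M2^{b(N-N_1)}\big)=\exp\big(-\tfrac12M2^{bN}\big), \]
which closes the induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:noexcess}]
Suppose a realized profile $F$ gives excess $t_0\ge L^{-\gamma/400}$ to a cube of side $s_0\ge L^{0.99}$. That cube contains a crowded cube $Q$ with $t\ge t_0$ and $st^{1/\gamma}\ge s_0t_0^{1/\gamma}$. Hence $st^{2/\gamma}\ge L^{0.985}$, and the rank of $Q$ satisfies $2^{N+1}\ge L^{0.005}$.

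There are at most $L^C$ choices of $(Q,N)$. For each one, the bound $0\le F\le L^{2.05}$, together with \eqref{eq:range}, \eqref{eq:L1} and Lemma~\ref{lem:net}, provides at most $\exp(C_\epsilon L^\epsilon)$ functions $P$, one of which satisfies \eqref{eq:located}. Take $\epsilon=b/400$ and sum the bound of Lemma~\ref{lem:two}.
\end{proof}

We will always use the proposition in the following way. Stabilize $\eta$ in a set $V\subset\Lambda_L$, let $\xi$ be the final configuration in $V$, and put $F=G_V(\eta-\xi)$. By Lemmas~\ref{lem:least} and~\ref{lem:potential}, with overwhelming probability $F$ is a realized profile on each dyadic cube $Q\subset V$, of side $s$, on which $F\ge s^2$ and $G_V\eta\le L^{2.05}$. Thus with overwhelming probability,
\begin{equation}\label{eq:use}
\xi_Q\le z(s)+L^{-c}\quad\mbox{for all such $Q$ with }s\ge L^{0.99}.
\end{equation}

\subsection{The rate of convergence of $z(s)$}\label{sec:rate}

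In a box of side $L$, the final density is bounded below by $z$ at a large scale and above by $z$ at a smaller one. Since $z$ is nondecreasing, it must be nearly constant between the two.

\begin{lemma}\label{lem:sandwich}
Let $\eta$ be the sum of a deterministic $\{0,1\}$-valued configuration and a Poisson$(2)$ configuration, both supported on $\Lambda_L$. Let $\xi$ be its stabilization in $\Lambda_L$, and $G=G_{\Lambda_L}$. With overwhelming probability,
\[ z(L^{0.999})\,G\one-L^{2-c}\le G\xi\le z(2L^{0.99})\,G\one+L^{2-c}. \]
\end{lemma}

\begin{proof}
Let $s$ be the power of $2$ in $[L^{0.99},2L^{0.99})$. By \eqref{eq:poisson}, $G\eta\le CL^2$ and $G(\eta-\xi)\ge G\one-L^{1.6}$. The latter is at least $s^2$ at distance $2s$ or more from $\partial\Lambda_L$. So by \eqref{eq:use}, $\xi^{(s)}\le z(s)+L^{-c}$ outside a set of $CsL^{d-1}$ sites. The upper bound follows from \eqref{eq:smallset} and Lemma~\ref{lem:dyadic}(b).

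For the lower bound we may assume that $\zeta:=z(L^{0.999})-L^{-1/5}$ is nonnegative. Let $G'=G_{\Lambda_{L+2}}$ and
\[ W=G'(\eta-\zeta)+3L^{1.6}. \]
Outside $\Lambda_L$ we have $G'\one\le CL$ and, by \eqref{eq:poisson}, $G'\eta\le2L^{1.6}$. By the maximum principle, $0\le(G'-G)\one\le CL$ and $0\le(G'-G)\eta\le2L^{1.6}$ everywhere. As $\zeta\le2$, it follows that
\[ L^{1.5}\le W\le G(\eta-\zeta)+5L^{1.6}. \]
Lemmas~\ref{lem:compare}(a), \ref{lem:z}(b) and~\ref{lem:least} give $u_{\Lambda_L}\le W+L^{2-c}$ with overwhelming probability. Since $u_{\Lambda_L}\ge G(\eta-\xi)-L^{1.6}$ by Lemma~\ref{lem:potential}, we obtain $G\xi\ge\zeta G\one-2L^{2-c}$.
\end{proof}

\begin{proposition}\label{prop:rate}
We have $\zeta_*=\zeta_c$, and $0\le\zeta_*-z(s)\le Cs^{-c}$ for all $s\geq1$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:rate} and Theorem~\ref{thm:subcritical}]
\emph{The rate.} Evaluate Lemma~\ref{lem:sandwich} at the origin, where $G\one\ge L^2$. This gives the deterministic inequality $z(L^{0.999})\le z(2L^{0.99})+2L^{-c}$ for large $L$. Hence $z(s^{1.005})-z(s)\le Cs^{-c}$ for large $s$. Summing along the sequence $s,s^{1.005},s^{1.005^2},\ldots$ proves the rate.

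\medskip\noindent\emph{Below $\zeta_*$.} Let $\eta$ be Poisson($\zeta$) on $\Z^d$, with $\zeta=\zeta_*-\epsilon$. Let $h\ge C\epsilon^{-C}$, and let $L$ range over $L_0,2L_0,4L_0,\ldots$, where $L_0=\lfloor\sqrt h\rfloor$. By the rate just proved, $\zeta+\epsilon/2\le z(\sqrt L)-L^{-1/5}$ for all these $L$. If $c_1$ is a small constant, then
\[ W_L=G_{\Lambda_{2L}}(\eta-\zeta)+2L^{1.6}+c_1\epsilon|x|^4/L^2 \]
satisfies $\eta+\Delta W_L\le\zeta+\epsilon/2$ on $\Lambda_{2L}$. Apply \eqref{eq:poisson} and Lemmas~\ref{lem:compare}(a) and~\ref{lem:z}(b). With probability at least $1-e^{-L_0^c}$, for every $L$ there is an odometer $f_L$ stabilizing $\eta$ on $\Lambda_L$ with
\[ \big|f_L(x)-c_1\epsilon|x|^4/L^2\big|\le CL^{2-1/40}\quad\mbox{on }\bar\Lambda_L. \]
Since $\epsilon L_0^{1/40}$ is large, $f_{2L}<f_L$ on $\partial\Lambda_L$. Thus $f(x)=\min\{f_L(x)\mid x\in\bar\Lambda_L\}$ is attained at an $L$ with $x\in\Lambda_L$. By \eqref{eq:monotone}, $f$ stabilizes $\eta$ on all of $\Z^d$. Hence $u_\infty\le f_{L_0}(0)\le h$. This proves Theorem~\ref{thm:subcritical} with $\zeta_*$ in place of $\zeta_c$, and shows that $\zeta_*\le\zeta_c$.

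\medskip\noindent\emph{Above $\zeta_*$.} Let $\zeta>\zeta_*$. We show that a large seed spreads forever. In this paragraph, constants may depend on $\zeta$ and $\zeta_*$. Choose $\epsilon$ small and then $R_0$ large, and let $R_k=(1+\epsilon)^kR_0$. Let $\eta$ be a Poisson($\zeta$) configuration with two extra particles at each site of $\B_{R_0}$. Define
\[ \mathcal H_k=\big\{u_{\B_{R_k}}\ge R_k^{1.99}\mbox{ on }\B_{(1-\epsilon)R_k}\big\}. \]
Fix $k$, and take $L=\lceil R_k\rceil$, $V=\B_{R_k}$ and $F=G_V(\eta-\xi)$, where $\xi$ is the stabilization in $V$. Note that $G_V\one(x)\ge R_k^2-|x|^2$, which is at least $\epsilon R_k^2$ on $\B_{(1-\epsilon)R_k}$. If $k=0$, then $F\ge G_V\one$, so $\mathcal H_0$ has overwhelming probability by Lemma~\ref{lem:potential}.

Let $k\ge1$ and suppose $\mathcal H_{k-1}$ occurs. By monotonicity in the domain, $u_V\ge R_{k-1}^{1.99}$ on $\B_{(1-2\epsilon)R_k}$. Let $s$ be as in the proof of Lemma~\ref{lem:sandwich}. Outside an event of negligible probability, \eqref{eq:use} gives $\xi^{(s)}\le\zeta_*+L^{-c}$ on $\B_{(1-3\epsilon)R_k}$. A random walk killed on leaving $V$ spends expected time at most $C\epsilon^2R_k^2$ in the remaining shell. So by \eqref{eq:poisson} and Lemma~\ref{lem:dyadic}(b),
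\[ F\ge(\zeta-\zeta_*)G_V\one-C\epsilon^2R_k^2-L^{2-c}. \]
For small $\epsilon$, the right side is at least $\frac12(\zeta-\zeta_*)\epsilon R_k^2$ on $\B_{(1-\epsilon)R_k}$. Hence $\PP(\mathcal H_{k-1}\setminus\mathcal H_k)\le e^{-R_k^c}$.

With positive probability all the $\mathcal H_k$ occur, and then $u_\infty=\infty$. The law of $\eta$ is absolutely continuous with respect to the Poisson($\zeta$) law. So $\PP_\zeta(u_\infty=\infty)>0$ for every $\zeta>\zeta_*$, which gives $\zeta_c\le\zeta_*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:box}]
Run the stationary chain for a Poisson number of steps with mean $2\,\#\Lambda_L$. The result $\xi$ is again stationary. By the abelian property, it is the stabilization of the starting state plus a Poisson($2$) configuration. Lemma~\ref{lem:sandwich} and Proposition~\ref{prop:rate} give $|G(\xi-\zeta_c)|\le L^{2-c}$ with overwhelming probability.

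Given a box $\Lambda\subset\Lambda_L$, let $w=L^{1-c/3}$. Choose $0\le\psi\le1$ supported in $\Lambda$, equal to $1$ at distance more than $w$ from the complement of $\Lambda$, with $|\Delta\psi|\le Cw^{-2}$. Summation by parts gives
\[ \Big|\sum_\Lambda(\xi-\zeta_c)\Big|\le CwL^{d-1}+\Big|\sum(\Delta\psi)\,G(\xi-\zeta_c)\Big|\le CL^{d-c/3}.\qedhere \]
\end{proof}

\subsection{The point source}\label{sec:point}

From now on the initial capacities are standard, and constants may depend on $\lambda$. A barrier will show that the odometer is small outside the expected ball. To show that it vanishes there, we need to know that activity tends to leave particles behind. For ARW the following is the weak stabilization argument of Stauffer and Taggi \cite{StT}.

\begin{lemma}\label{lem:leftbehind}
Stabilize a configuration in a finite set $V$, with odometer $u$ and final configuration $\xi$. If $x$ and its neighbors lie in $V$, then
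\[ \PP(u(x)>0)\le C\sum_{|y-x|\le1}\PP(\xi(y)=1). \]
\end{lemma}

\begin{proof}
For ARW, perform legal jumps for as long as possible, but jump from $x$ only when it holds at least two particles. This does not examine the capacities at $x$. If $x$ ends empty, it was never occupied, and $u(x)=0$. Otherwise its current capacity is $1$ with probability $q$, in which case the stabilization is complete. So $\PP(\xi(x)=1)\ge q\,\PP(u(x)>0)$.

For the sandpile, always topple the first unstable site in some fixed order. Let $Z$ be the event that $u(x)>0$ but $\xi$ vanishes at $x$ and its neighbors. On $Z$, let $y$ be the neighbor that receives the last particle from $x$. Then $y$ topples again later. Its last jump goes to some $y'\ne x$, since $x$ ends empty. Change this instruction $I_y(u(y))$ from $y'$ to $x$.

The odometer $u$ still stabilizes, because $u(x)$ is even and $x$ now holds one particle. So the new true odometer is at most $u$. The old sequence remains legal through the last toppling of $y$. Hence the new odometer agrees with $u$ at $x$ and at $y$, and $x$ ends occupied. For fixed $y$, $y'$ and $k=u(y)$, the change is injective and measure preserving, and its image lies in $\{\xi(x)=1,\ u(y)=k\}$. Summing over $y$, $y'$ and $k$ gives $\PP(Z)\le(2d)^2\,\PP(\xi(x)=1)$.
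\end{proof}

Our barrier is the divisible sandpile. For $\zeta>0$ and real $n>0$, let $r_\zeta=(n/\zeta\omega_d)^{1/d}$. By Levine and Peres \cite[Theorem~1.3]{LP} (the case $d=1$ is elementary), there is a function $v_{n,\zeta}\ge0$, nondecreasing in $n$ and supported in $\B_{r_\zeta+C}$, such that
\[ \nu_{n,\zeta}:=n\delta_0+\Delta v_{n,\zeta}\in[0,\zeta],\qquad\nu_{n,\zeta}=\zeta\ \mbox{ on }\B_{r_\zeta-C}. \]

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
Let $L=\lceil4r\rceil$, $G=G_{\Lambda_L}$ and $\eta=n\delta_0$. Let $u$ and $\xi$ be the odometer and final configuration in $\Lambda_L$, and put $F=G(\eta-\xi)$.

\medskip\noindent\emph{The outer bound.} Let $\zeta=z(\sqrt L)-L^{-1/5}$. By Proposition~\ref{prop:rate} and $\zeta_c>0$, we have $r_\zeta\le r+L^{1-c}$. Apply Lemma~\ref{lem:compare}(a) to $W=v_{n,\zeta}+L^{1.5}$, together with Lemmas~\ref{lem:z}(b) and~\ref{lem:least}. With overwhelming probability,
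\[ u\le h:=CL^{1.975}\quad\mbox{outside }\B_{r_\zeta+C}. \]
Let $m=\EE u$. The odometer is dominated by that of $n$ independent walks, so $\EE u(x)^2\le C(nL)^2$. By Cauchy--Schwarz, outside $\B_{r_\zeta+C}$ we have $m(x)\le h\,\PP(u(x)>0)+\iota$, with $\iota$ negligible.

By Wald's identity, $\Delta m(x)=\PP(\xi(x)=1)\ge0$ for $x\in\Lambda_L\setminus\{0\}$. Put
\[ \tilde m(x)=\sum_{|y-x|\le1}m(y)=(2d+1)m(x)+2d\,\Delta m(x). \]
Lemma~\ref{lem:leftbehind} says that $\PP(u(x)>0)\le C\Delta\tilde m(x)$. Therefore, for some constant $C_1$,
\[ \tilde m-C_1\iota\le C_1h\,\Delta\tilde m\quad\mbox{on }\B_{3r}\setminus\B_{r_\zeta+C}. \]
Let $w=L^{0.99}$ and $r_\zeta+2w\le|x|\le r_\zeta+3w$. Run a simple random walk $X_k$ from $x$ until the first time $\sigma$ that it has moved distance $w$. Up to time $\sigma$, the process $(1+1/C_1h)^{-k}(\tilde m(X_k)-C_1\iota)$ is a submartingale. Hence
\[ \tilde m(x)\le C_1\iota+CnL\;\EE(1+1/C_1h)^{-\sigma}. \]
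This is negligible, because $\sigma\ge L^{1.977}$ with overwhelming probability. So with overwhelming probability no particle ever jumps from this shell, and none gets beyond it. On this event the process in $\Lambda_L$ is the process in $\Z^d$, and $A(n)\subset\B_{r+L^{1-c}}$.

\medskip\noindent\emph{The density.} Call a dyadic cube in $\Lambda_L$ \emph{far} if it misses $\B_{L^{1-1/(25d)}}$. On far cubes $G\eta\le L^{2.05}$. By Lemma~\ref{lem:potential} we may assume that on them $F\ge-L^{1.6}$, and of course $\Delta F=\xi\in[0,1]$. Call $Q$ \emph{light} if $\xi_Q\le\zeta_c+L^{-c}$, with the exponent from \eqref{eq:use}. We claim that, on the event \eqref{eq:use}, there is a constant $k$ with the following property: a far cube of side $s\ge2^kL^{0.99}$ that is not light contains a light dyadic cube of side $2^{-k}s$.

Indeed, since $\xi_Q\ge\zeta_c$ and $\xi\le1$, there is a bump function $\psi$ in $Q$, supported at distance $cs$ from $\partial Q$, such that
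\[ |\Delta\psi|\le Cs^{-2},\qquad\sum F\Delta\psi=\sum\xi\psi\ge cs^d. \]
So $F(x)\ge cs^2$ at some $x\in Q$ at distance at least $cs$ from $\partial Q$. On a ball of radius $2\varrho$ about $x$ inside $Q$, the function $F+L^{1.6}$ is within $C\varrho^2$ of a nonnegative harmonic function. By Harnack's inequality, $F\ge cs^2-C\varrho^2-L^{1.6}$ within distance $\varrho$ of $x$. Taking $\varrho$ to be a small multiple of $s$, we find a dyadic subcube of side $2^{-k}s$ on which $F\ge(2^{-k}s)^2$. It is light by \eqref{eq:use}, and the claim follows.

Let $S$ be the power of $2$ in $[L^{0.995},2L^{0.995})$. Start with a far cube of side $S$, and repeatedly subdivide each cube that is not light into $2^{kd}$ equal cubes. By the claim, after $c\log L$ rounds all but a fraction $L^{-c}$ of the original cube is covered by disjoint light cubes. Hence $\xi^{(S)}\le\zeta_c+L^{-c}$ on all far cubes of side $S$, with a smaller $c$.

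Write $\nu=\nu_{n,\zeta_c}$ and $v=v_{n,\zeta_c}$. Combining the last bound with the outer bound gives $\sum(\xi^{(S)}-\nu)^+\le L^{d-c}$. Both functions have total mass $n$, so
\begin{equation}\label{eq:L1final}
\sum|\xi^{(S)}-\nu|\le2L^{d-c}.
\end{equation}
The sums of $\xi$ and $\xi^{(S)}$ over a box differ by at most $CSL^{d-1}$. This proves the second assertion of the theorem.

\medskip\noindent\emph{The inner bound.} Since $v=G(\eta-\nu)$, it follows from \eqref{eq:L1final}, \eqref{eq:smallset} and Lemma~\ref{lem:dyadic}(b) that $F\ge v-L^{2-c}$. Let $w'=L^{1-c/3}$ with the same $c$, and let $n'=\zeta_c\omega_d(r-w')^d$. The function $v-v_{n',\zeta_c}$ is nonnegative, and its Laplacian on $B=\B_{r-w'-C}$ is $-(n-n')\delta_0$. So for $|x|\le r-2w'$,
\[ v(x)\ge(n-n')\,G_B(x,0)\ge C^{-1}(r^{d-1}w')(w'r^{1-d})=C^{-1}w'^2. \]
Thus $F\ge w'^2/2C$ on $\B_{r-2w'}$. By Lemma~\ref{lem:potential}, $u>0$ at those sites of this ball where $G\eta\le L^{2.05}$. At the rema
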